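\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ta}{\widetilde{\alpha}}
\newcommand{\into}{\mathbin{\lrcorner}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Ext}{Ext}

\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}{Remark}[section]

\title{K\"ahler Einstein Metrics on Complete Intersections of Small Index}
\author{Claude}
\date{Autonomous unpublished manuscript}
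\begin{document}
\maketitle

\begin{abstract}
We show that K-semistability and K-stability pass from a Fano manifold to a Fano complete intersection in it, of any codimension, provided that the index is at most the degree of each equation. Singularities are allowed, subject to a bound on the minimal exponent. It follows that every smooth Fano complete intersection of index two in projective space has a K\"ahler Einstein metric, in all dimensions and multidegrees. It also follows that a Fano hypersurface of degree $d\geq\max\{3,\frac{n+2}{2}\}$ in $\CP^{n+1}$ is K-stable whenever its minimal exponent is greater than $\frac{n+2}{d}$. In this range of degrees, this strengthens a theorem of S.~G.~Park from GIT stability to K-stability.
\end{abstract}

\section{Introduction}

The K\"ahler Ricci flow on a Fano manifold converges to a K\"ahler Einstein (KE) metric as soon as such a metric exists (Perelman, Tian and Zhu \cite{TZ}). For a given manifold, the difficulty is therefore to prove existence. Chen and Wang \cite{CW} did this along the flow for manifolds with a large $\alpha$-invariant and for certain branched covers of KE manifolds. Their examples include the intersections of two quadrics in $\CP^4$ and the cubic surfaces with enough symmetry. The remaining cubic surfaces are KE by Tian's theorem \cite{Tian90}. Today we know that a Fano manifold is KE if and only if it is K-polystable (\cite{CDS}, \cite{Tian15}). But K-stability remains hard to verify for every member of a family, because symmetry and openness only reach the general member.

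The basic test case is the conjecture that every smooth Fano complete intersection, other than a linear space or a quadric, is K-stable (cf.\ \cite{CDG}, and \cite[Problem 6]{XZ} for hypersurfaces). Let $n$ be the dimension, $k$ the codimension and $r$ the index. For hypersurfaces the conjecture was proved by Fujita \cite{Fu19} when $r=1$, and by Abban and Zhuang when $r=2$ (\cite{AZ22}) or $n\geq r^3$ (\cite{AZ23}). Cubics of dimension three and four were treated in \cite{LiuXu} and \cite{Liu}. In higher codimension, it was proved for two quadrics by Arezzo, Ghigi and Pirola \cite{AGP}, for $r=1$ and $n\geq 10k$ by Zhuang \cite{Zhuang}, and for index one hypersurfaces in quadrics by Hu \cite{Hu}. Campo, DeVleming and Duarte Guerreiro \cite{CDG} proved it for the general member of each family. For singular varieties, Liu and Zhuang \cite{LZ} obtained results in index one and large dimension. Park \cite{Park} found a sharp condition for the weaker property of GIT stability: a hypersurface of degree $d\geq3$ in $\CP^{n+1}$ is GIT stable if its minimal exponent $\ta$ is greater than $\frac{n+2}{d}$.

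In this paper we prove a Lefschetz theorem for K-stability. Let $Y$ be a Fano manifold with $-K_Y=\ell H$, and let $X\subset Y$ be a complete intersection of members of $|d_1H|,\dots,|d_kH|$. Put $r=\ell-\sum d_i$ and suppose that
\[
1\leq r\leq \min_i d_i .
\]
We allow $X$ to have $1$-Du Bois singularities, such as nodes in dimension at least three. If $k=1$, we only need $\ta(X)\geq \ell/d_1$. We show that \emph{$X$ is K-semistable if $Y$ is K-semistable, and K-stable if $Y$ is K-stable} (Theorem~\ref{thm:descent}). No symmetry or genericity is assumed, and $k$ is arbitrary.

There are two main applications. First, \emph{every smooth Fano complete intersection in projective space whose index is at most its smallest degree is KE} (Theorem~\ref{thm:ci}). In particular, the conjecture above holds in index two for all dimensions and multidegrees. Second, \emph{Park's condition implies K-stability when $\frac{n+2}{2}\leq d\leq n+1$} (Theorem~\ref{thm:singular}). For example, a hypersurface of such a degree with only ordinary multiple points is K-stable unless it is a cone. We do not prove the conjecture when the index exceeds the smallest degree.

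The proof does not estimate log canonical thresholds. We show that every special test configuration of $X$ extends to a test configuration of $Y$, with proportional Futaki invariant. An extension always exists if the equations of $X$ are given large weights, and the problem is to lower these weights to zero. The intermediate complete intersections have large index, so we must treat all the equations at once. The obstruction to lowering the weights is the Kodaira--Spencer class of a smoothing of the cone over $X$. When $r\leq\min d_i$, this class has coefficients in logarithmic differential forms. It can then be pulled back by rational maps, and this forces it to vanish on the central fibre.

The paper is arranged in the following way. Section 2 fixes the notation and lists the known results that we use. Section 3 proves the extension theorem. Section 4 applies it to K-stability, to KE metrics and to the K\"ahler Ricci flow.

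Several ideas come from earlier work. The extension with large weights is a deformation to the normal cone, whose use in comparing a Fano manifold with a divisor goes back at least to Li and Sun \cite{LS}. We compactify negative weight deformations of cones as Pinkham did \cite{Pi}. We recognize a cone by its Euler field as in Wahl's paper \cite{Wa}. The class in Lemma~\ref{lem:hodge} comes from Griffiths' description of the Hodge filtration by the order of poles. The link between the minimal exponent and stability is due to Park \cite{Park}.

\section{Basic Facts on Cones and Singularities}

By a \emph{cone} we mean a finitely generated graded normal Gorenstein domain $P=\bigoplus_{m\geq0}P_m$ with $P_0=\C$ and $P_m\neq0$ for all large $m$. Its canonical module has a homogeneous generator $\Omega_P$, unique up to a constant. This is a nowhere vanishing form of top degree on the smooth part of $\Spec P$. We call $\ell=\deg\Omega_P$ the \emph{index} of $P$. For example, let $V$ be a Fano variety with Gorenstein canonical singularities, and let $-K_V=\ell H$ for a line bundle $H$. By Kodaira vanishing, $\bigoplus_m H^0(V,mH)$ is a cone of index $\ell$.

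A \emph{filtration} $F$ of $P$ is a decreasing multiplicative filtration by graded subspaces $F^aP$. We require that it is finite on each $P_m$, that its jumps are rational with bounded denominators, and that $P_0$ has weight zero. The ring $\gr P$ has two gradings, which we call \emph{degree} and \emph{weight}. We call $F$ \emph{normal} if $\gr P$ is a finitely generated normal domain, and \emph{trivial} if the weight is a constant multiple of the degree.

Let $F$ be normal with integer weights. Its Rees algebra is
\[
\mathcal P=\bigoplus_{a\in\Z}t^{-a}F^aP\subset P[t,t^{-1}],\qquad \mathcal P/(t)=\gr P .
\]
Regard $\Omega_P$ as a rational relative form on $\Spec\mathcal P\to\A^1$. Its divisor is a multiple of the prime divisor $\{t=0\}$. We define
\begin{align*}
A(F)&=\operatorname{ord}_{\{t=0\}}\Omega_P,\\
S(F)&=\lim_{m\to\infty}\frac{\sum_a a\dim\gr^aP_m}{m\dim P_m},\\
\beta(F)&=A(F)-\ell\, S(F).
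\end{align*}
We may \emph{reindex} $F$, replacing $\wt$ by $b(\wt-\lambda\deg)$ with $b,\lambda\in\Q$ and $b>0$. This amounts to a base change in $t$ and a rescaling of the cone by a power of $t$. Its effect is
\begin{equation}\label{eq:reindex}
A\mapsto b(A-\lambda\ell),\qquad S\mapsto b(S-\lambda),\qquad \beta\mapsto b\beta .
\end{equation}
Thus we can always arrange that the weights are integers and $A=0$.

Suppose $P$ is the cone of $(V,H)$ as above. We call a normal filtration \emph{special} if $\gr P=\bigoplus_m H^0(V_0,mH_0)$, where $V_0$ is a klt Fano variety and $H_0$ is a Weil divisor with $-K_{V_0}\sim \ell H_0$.

\begin{proposition}[\cite{LX}, \cite{BHJ}]\label{prop:K}
Let $P$ be the cone of $(V,H)$.
\begin{enumerate}
\item A normal filtration $F$ with integer weights defines a normal test configuration $\Proj\mathcal P$ of $V$. Its Donaldson--Futaki invariant is a positive multiple of $\beta(F)$.
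\item If $\beta\geq0$ for all special filtrations, then $V$ is K-semistable. If $\beta>0$ for all nontrivial special filtrations, then $V$ is K-stable.
\end{enumerate}
\end{proposition}

Here is the translation from the usual statements. If $A(F)=0$, then $\cO(\ell)$ is the relative anticanonical class with its natural linearization. The intersection formula for the Donaldson--Futaki invariant then gives $-\ell S(F)$. For the second part, Li and Xu \cite{LX} reduce the problem to special test configurations $\mathcal V$. The closure of $H\times\C^*$ is a $\Q$-Cartier Weil divisor $\mathcal H$ with $\ell\mathcal H\sim-K_{\mathcal V}$. The sheaves $\cO(m\mathcal H)$ are Cohen--Macaulay by \cite[Corollary 5.25]{KM}, and for $m\geq 0$ they have no higher cohomology. Hence $\bigoplus_m H^0(\mathcal V,m\mathcal H)$ is the Rees algebra of a special filtration.

\begin{proposition}\label{prop:der}
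Let $V_0$ be a klt Fano variety of dimension $n\geq2$ with $-K_{V_0}\sim rH_0$. Then $\bigoplus_m H^0(V_0,mH_0)$ has no nonzero derivation of degree $\leq-r$.
\end{proposition}

\begin{proof}
A derivation of degree $-m\leq -r$ induces a section of
\[
T_{V_0}(-mH_0)=\Omega^{n-1}_{V_0}\big((r-m)H_0\big)
\]
on the smooth part of $V_0$. If $m>r$, this section is zero by Bogomolov--Sommese vanishing \cite[Theorem 7.2]{GKKP}. If $m=r$, it is zero by \cite[Theorem 5.1]{GKKP}, because $V_0$ is rationally connected \cite{Zhang}. So the derivation is the Euler field times a section of $-mH_0$. Such a section is zero.
\end{proof}

\begin{proposition}[\cite{EV}, {\cite[Theorem 31.1]{MP1}}]\label{prop:log}
Let $\pi:W\to U$ be a proper birational morphism of smooth varieties. Let $\Delta\subset U$ and $\Delta_W=\pi^{-1}(\Delta)_{\rm red}$ be simple normal crossing divisors, and suppose $\pi$ is an isomorphism over $U\setminus\Delta$. Then the natural map
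$\Omega^p_U(\log\Delta)\to R\pi_*\Omega^p_W(\log\Delta_W)$
is an isomorphism for all $p$.
\end{proposition}

The rest of this section is needed only for singular varieties. Let $X$ be a local complete intersection of codimension $k$ in a smooth variety. Its \emph{minimal exponent} $\ta(X)\in\Q\cup\{\infty\}$ is defined in \cite{Sa} for $k=1$ and in \cite{CDMO} in general. It is infinite if $X$ is smooth. For a hypersurface point of dimension $n$ and multiplicity $m\geq2$ with smooth projectivized tangent cone, it equals $\frac{n+1}{m}$. One says that $X$ is \emph{$1$-Du Bois} if $\cO_X$ and the sheaf $\Omega^1_X$ of K\"ahler differentials agree with the Du Bois complexes $\underline\Omega^0_X$ and $\underline\Omega^1_X$.

\begin{proposition}[\cite{Sa}, \cite{CDMO}, \cite{MP4}, \cite{St}]\label{prop:DB}
The following statements hold.
\begin{enumerate}
\item $X$ has rational singularities if and only if $\ta(X)>k$. It is $1$-Du Bois if and only if $\ta(X)\geq k+1$.
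\item The minimal exponent at a point does not increase under proper intersection with a smooth hypersurface of the ambient variety.
\item Let $X\subset Z$ be a closed subvariety, with $X$ and $Z$ both $1$-Du Bois and $Z\setminus X$ smooth. Let $\pi:\widetilde Z\to Z$ be a log resolution which is an isomorphism over $Z\setminus X$, and let $E=\pi^{-1}(X)_{\rm red}$. Then
\[
R\pi_*\Omega^1_{\widetilde Z}(\log E)(-E)\cong\ker(\Omega^1_Z\to\Omega^1_X).
\]
\end{enumerate}
\end{proposition}

The last part is Steenbrink's exact triangle $R\pi_*\Omega^1_{\widetilde Z}(\log E)(-E)\to\underline\Omega^1_Z\to\underline\Omega^1_X$.

\begin{proposition}[\cite{MP2}, \cite{MP3}]\label{prop:MP}
Let $X$ be a divisor in a smooth variety $Y$ of dimension $n+1$. Suppose $\ta(X)\geq1+\alpha$, where $\alpha\in(0,1]$ is rational. Let $\mu:\widetilde Y\to Y$ be a log resolution which is an isomorphism over $Y\setminus X$. Put $E=\mu^{-1}(X)_{\rm red}$ and $L=\lceil\alpha\mu^*X\rceil$. Let $\mathcal G$ be the complex
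\[
\Omega^n_{\widetilde Y}(\log E)(-L)\longrightarrow\omega_{\widetilde Y}(E-L)\otimes\mu^*T_Y,
\qquad \eta\mapsto\sum_j(\mu^*dx_j\wedge\eta)\otimes\partial_{x_j},
\]
in degrees $-1$ and $0$. Then $R\mu_*\mathcal G$ is an invertible $\cO_X$-module placed in degree $0$.
\end{proposition}

Indeed, let $h$ be a local equation of $X$. By \cite[Theorem 8.1]{MP2}, $R\mu_*\mathcal G$ is locally the quotient $I_1h^{-1-\alpha}\omega_Y/I_0h^{-\alpha}\omega_Y$ of two steps of the Hodge filtration, where $I_0$ and $I_1$ are the Hodge ideals of $\alpha X$. Both ideals are trivial by \cite[Corollary C]{MP3}.

\section{Extension of Test Configurations}

Throughout this section, $Y$ is a Fano manifold of dimension $n+k$ with $n\geq 2$, and $-K_Y=\ell H$ for an ample line bundle $H$. The sections $f_i\in H^0(Y,d_iH)$, $1\leq i\leq k$, cut out a subscheme $X$ of dimension $n$. We put $r=\ell-\sum d_i$ and assume
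\begin{gather}
1\leq r\leq\min_i d_i,\label{eq:index}\\
\ta(X)\geq k+1,\qquad\text{or}\qquad k=1\ \text{ and }\ \ta(X)\geq1+\frac r{d_1}.\label{eq:sing}
\end{gather}
Condition \eqref{eq:sing} holds if $X$ is smooth. By Proposition~\ref{prop:DB}, $X$ is a Fano variety with Gorenstein canonical singularities, and $-K_X=rH$.

Let $B$ be the cone of $(Y,H)$. It is Cohen--Macaulay, so it is free over $\C[f_1,\dots,f_k]$, and $R=B/(f_1,\dots,f_k)$ is the cone of $(X,H)$. We will often use the following standard fact. A finitely generated positively graded algebra is a normal domain if its quotient by a homogeneous nonzerodivisor of positive degree is a normal domain.

We first construct a cohomology class which does not depend on any test configuration. For $c\in\C^k$, define
\[
C=B[u]/(f_1-c_1u^{d_1},\dots,f_k-c_ku^{d_k}),\qquad \deg u=1,\qquad Z=\Proj C .
\]
The ring $C$ is free over $\C[u]$, and it is a cone of index $r+1$. The variety $Z$ has dimension $n+1$ and contains $X=\{u=0\}$ as a Cartier divisor. The complement $Z\setminus X$ is the fibre $\{f=c\}$ in $\Spec B$. We call $c$ \emph{general} if $c\neq0$ and this fibre is smooth. By generic smoothness, the general $c$ are Zariski dense in $\C^k$. Fix one of them and put $Z^\circ=Z\setminus\Sing X$. This is a smooth variety, and we still write $X$ for the smooth divisor $X\cap Z^\circ$.

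Let $\cT$ be the sheaf on $Z^\circ$ of vector fields of degree zero on the cone which annihilate $u$. Locally we can write $u=zh$, where $h$ is a unit of degree one and $z$ is an equation of $X$. A field $\theta+g\,h\partial_h$, with $\theta\in T_{Z^\circ}$, annihilates $u$ if and only if $\theta(z)=-gz$. Therefore $\cT=T_{Z^\circ}(-\log X)$. If $\xi$ is the Euler field of $C$, the form
\[
\sigma_Z=u^{-r-1}\,\xi\into\Omega_C
\]
generates $\omega_Z((r+1)X)$. Contraction with $\sigma_Z$ gives
\begin{equation}\label{eq:contract}
\cT(-rX)\cong\Omega^n_{Z^\circ}(\log X).
\end{equation}
Now we use \eqref{eq:index}. It implies
\begin{equation}\label{eq:trivial}
C/(u^r)=R[u]/(u^r).
\end{equation}
Let $e$ be the derivation of this ring which annihilates $u$ and multiplies $R_m$ by $m$. It is a global section of $\cT/\cT(-rX)$. Its coboundary and \eqref{eq:contract} define
\[
\kappa_Z\in H^1\big(Z^\circ,\Omega^n_{Z^\circ}(\log X)\big).
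\]

\begin{lemma}\label{lem:hodge}
There is a log resolution $\widetilde Z\to Z$ of $(Z,X)$, isomorphic over $Z^\circ$, such that $\kappa_Z$ is the restriction of a class in $H^1(\widetilde Z,\Omega^n_{\widetilde Z}(\log E_Z))$. Here $E_Z$ is the reduced preimage of $X$.
\end{lemma}

\begin{proof}
If $X$ is smooth, then $Z^\circ=Z$ and there is nothing to prove. Otherwise we treat the two alternatives in \eqref{eq:sing} separately.

\medskip
\noindent\textit{Case 1. $\ta(X)\geq k+1$.}

Near $X$, the variety $Z$ is a complete intersection in the total space of $H$, and $X$ is its intersection with the zero section. By Proposition~\ref{prop:DB}, both $X$ and $Z$ are $1$-Du Bois. Let $\mathcal K=\ker(\Omega^1_Z\to\Omega^1_X)$. The same proposition and Grothendieck duality give
\begin{equation}\label{eq:duality}
\Ext^1(\mathcal K,\omega_Z)=H^1\big(\widetilde Z,\Omega^n_{\widetilde Z}(\log E_Z)\big),
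\end{equation}
compatibly with restriction to $Z^\circ$.

Let $\mathcal E$ be the sheaf on $Z$ associated with the graded module $\Omega^1_{C/\C[u]}$. On $Z^\circ$ it is dual to $\cT$. In the local notation above,
\[
\mathcal E=\Big(\Omega^1_Z\oplus\cO_Z\frac{dh}h\Big)\Big/\Big(dz+z\frac{dh}h\Big),
\qquad \mathcal K=z\Omega^1_Z+\cO_Z\,dz .
\]
Sending $z\otimes\frac{dh}{h}$ to $-dz$ defines a surjection $\mathcal E(-X)\to\mathcal K$ which is an isomorphism away from $X$. Near $X$, the sheaf $\mathcal E$ is the cokernel of the map of vector bundles given by $df_1,\dots,df_k$. This map remains injective modulo $z$, because $X$ is reduced. Hence $\mathcal E$ has no $z$-torsion, and $\mathcal E(-X)\cong\mathcal K$.

The derivation $e$ is a homomorphism $\mathcal E\to\cO_Z/\cO_Z(-rX)$ defined on all of $Z$. Its coboundary lies in
\[
\Ext^1\big(\mathcal E,\cO_Z(-rX)\big)\cong\Ext^1(\mathcal K,\omega_Z),
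\]
and it restricts to $\pm\kappa_Z$ on $Z^\circ$. Now apply \eqref{eq:duality}.

\medskip
\noindent\textit{Case 2. $k=1$ and $\ta(X)\geq1+\alpha$, where $\alpha=r/d_1$.}

Write $f=f_1$ and $d=d_1$. The projection $p:Z\to Y$ is a cyclic cover of degree $d$ branched along $X$. Put $Y^\circ=Y\setminus\Sing X$. On $Y^\circ$, let $\kappa_Y$ be the coboundary of $1$ in the sequence
\begin{equation}\label{eq:normal}
0\to T_Y(-\log X)(-X)\to T_Y(-X)\to\cO_X\to0 .
\end{equation}
Choose local vector fields $\nu_a$ of degree $-d$ on the cone over $Y^\circ$ with $\nu_a(f)=1$. The fields $f\nu_a$ induce local lifts of $1$ in \eqref{eq:normal}. If $\xi_B$ is the Euler field of $B$, then $\xi_B-d\cdot f\nu_a$ annihilates $f$, so it defines a local section of $\cT$. This section lifts $e$. It follows that the coboundary of $e$ is the image of $-d\cdot p^*\kappa_Y$.

Let $\varpi$ be a nowhere vanishing section of $K_Y+\ell H$. Comparing divisors, we see that $\sigma_Z$ is a constant multiple of $u^{-r}p^*(\varpi/f)$. Thus, up to a nonzero constant,
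\begin{equation}\label{eq:cover}
\kappa_Z=u^{-r}p^*\big(\kappa_Y\into(\varpi/f)\big).
\end{equation}

Apply Proposition~\ref{prop:MP} to a resolution $\mu$ which is an isomorphism over $Y^\circ$. Over $Y^\circ$, contraction with $\varpi/f$ identifies $\mathcal G\otimes\mu^*(rH)$ with the first map in \eqref{eq:normal}. So $R\mu_*\mathcal G\otimes rH$ is a line bundle on $X$ which is trivialized on the smooth part. Since $X$ is normal, the section $1$ extends to $X$. Its image under
\[
\mathbb H^0\big(\widetilde Y,\mathcal G\otimes\mu^*(rH)\big)\to
H^1\big(\widetilde Y,\Omega^n_{\widetilde Y}(\log E)(-L)\otimes\mu^*(rH)\big)
\]
extends $\pm\kappa_Y\into(\varpi/f)$.

Choose $\widetilde Z$ so that it maps to $\widetilde Y$. The divisor of $u^r$ on $\widetilde Z$ is the pullback of $\alpha\mu^*X$, which is at most the pullback of $L$. Therefore pulling back this class and dividing by $u^r$ gives a class with coefficients in $\Omega^n_{\widetilde Z}(\log E_Z)$. By \eqref{eq:cover}, a multiple of it extends $\kappa_Z$.
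\end{proof}

From now on we fix a special filtration $F$ of $R$ with integer weights and $A(F)=0$. We write $G=\gr R$. A filtration of $B$ is called an \emph{extension of slope $\lambda$} if it has the following properties.
\begin{itemize}
\item The map $B\to R$ preserves the filtrations.
\item $f_i\in F^{\lambda d_i}B$ for every $i$. We denote the class of $f_i$ in $\gr^{\lambda d_i}B$ by $s_i$.
\item The induced map $\gr B/(s_1,\dots,s_k)\to G$ is an isomorphism.
\end{itemize}

\begin{lemma}\label{lem:flat}
Let $F_B$ be an extension of slope $\lambda$. Then $\gr B$ is free over the polynomial ring $\C[s]=\C[s_1,\dots,s_k]$, and $F_B$ is normal. If $\lambda=0$, then $A(F_B)=0$ and
\begin{equation}\label{eq:futaki}
\beta(F_B)=\frac{\ell\,(n+1)}{r\,(n+k+1)}\,\beta(F).
\end{equation}
\end{lemma}

\begin{proof}
Lifts of a bihomogeneous basis of $G$ generate $\gr B$ over $\C[s]$. The Hilbert series of $\gr B$ is that of $B$, which is the Hilbert series of $G$ divided by $\prod(1-q^{d_i})$. So these lifts form a basis. In particular, $s_1,\dots,s_k$ is a regular sequence and $\gr B$ is a normal domain.

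Suppose $\lambda=0$. Then all weights are integers. Lifting the basis once more, we see that the Rees algebra $\mathcal B$ is free over $\C[t,f_1,\dots,f_k]$. The quotient $\mathcal B/(f_1,\dots,f_k)$ is the Rees algebra $\mathcal R$ of $F$. At the generic point of $\Spec G$, the map $(t,f)$ is therefore smooth. Near this point $t^{-A(F_B)}\Omega_B$ generates the relative canonical sheaf of $\Spec\mathcal B$. Its residue along $\{f=0\}$ is $t^{-A(F_B)}\Omega_R$, which must then generate the relative canonical sheaf of $\Spec\mathcal R$. Hence $A(F_B)=A(F)=0$.

For a filtered cone $P$, let $h_P(q)$ and $w_P(q)$ be the generating series of the dimensions and the total weights of the spaces $P_m$. Then
\[
\lim_{q\to1^-}(1-q)\frac{w_P(q)}{h_P(q)}=S\cdot\dim P .
\]
Since the $s_i$ have weight zero, $w_B/h_B=w_R/h_R$. Thus $(n+k+1)S(F_B)=(n+1)S(F)$, and \eqref{eq:futaki} follows.
\end{proof}

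The next lemma is the main step.

\begin{lemma}\label{lem:key}
Let $F_B$ be an extension of slope $\lambda>0$, and let $c$ be general. Put
\[
\Gamma=(\gr B)[u]/(s_1-c_1u^{d_1},\dots,s_k-c_ku^{d_k}).
\]
Then there is a degree preserving algebra homomorphism $\psi:G\to\Gamma$ which lifts the inclusion $G\subset G[u]/(u^r)=\Gamma/(u^r)$.
\end{lemma}

\begin{proof}
Reindex $F$ and $F_B$ together so that all weights are integers and the $f_i$ have weight zero. By \eqref{eq:reindex}, we now have $A(F)=-a$ for an integer $a>0$.

\medskip
\noindent\textit{Step 1. A degeneration of $Z$.}

As in Lemma~\ref{lem:flat}, $\mathcal B$ is free over $\C[t,f_1,\dots,f_k]$. Hence
\[
\mathcal C=\mathcal B[u]/(f_1-c_1u^{d_1},\dots,f_k-c_ku^{d_k})
\]
is free over $\C[t,u]$. It satisfies
\[
\mathcal C[t^{-1}]=C[t,t^{-1}],\qquad \mathcal C/(t)=\Gamma,\qquad \mathcal C/(u^r)=\mathcal R[u]/(u^r).
\]
The ring $\Gamma$ is a normal domain because $\Gamma/(u)=G$. So $\mathcal C$ is the Rees algebra of a normal filtration of $C$. Taking the residue along $\{u=0\}$ as in Lemma~\ref{lem:flat}, we find that $\Omega_C$ has order $-a$ along $\{t=0\}$.

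Let $\widehat U\subset\Spec\mathcal C$ be the open set where the map $(t,u)$ is smooth and where some two homogeneous elements of consecutive degrees are both nonzero. It is a principal $\C^*$-bundle over an open subset $U\subset\Proj\mathcal C$. Both $U$ and its divisor $\cX=\{u=0\}$ are smooth over $\A^1$. Let $U_0$ and $\widehat U_0$ be the fibres over $t=0$. Then
\[
U\setminus U_0=Z^\circ\times\C^* .
\]
The set $\widehat U_0$ contains the generic point of $\Spec G$ and all smooth points of $\Spec\Gamma$ at which $u\neq0$. So its complement in $\Spec\Gamma$ has codimension at least two. Consequently, every vector field on $\widehat U_0$ is a derivation of $\Gamma$.

\medskip
\noindent\textit{Step 2. The obstruction class.}

Let $\cT_U=T_{U/\A^1}(-\log\cX)$. As before, this is the sheaf of vector fields of degree zero on $\widehat U$ which annihilate $t$ and $u$. By Step 1, the form $t^a\sigma_Z$ generates $\omega_{U/\A^1}((r+1)\cX)$. Contraction with it gives
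\[
\cT_U(-r\cX)\cong\mathcal F,\qquad\text{where}\quad \mathcal F=\Omega^n_{U/\A^1}(\log\cX).
\]
The derivation $e$ preserves $\mathcal R[u]/(u^r)$, so it is a section of $\cT_U/\cT_U(-r\cX)$. Let $\kappa\in H^1(U,\mathcal F)$ be its coboundary. By construction,
\begin{equation}\label{eq:generic}
\kappa=t^a\kappa_Z\qquad\text{on } Z^\circ\times\C^* .
\end{equation}

\medskip
\noindent\textit{Step 3. $H^1(U,\mathcal F)$ has no $t$-torsion.}

It suffices to show that $H^0(U_0,\mathcal F|_{U_0})=0$. A nonzero section is $u^r$ times a $\C[u]$-linear derivation of $\Gamma$ of degree $-r$. Divide this derivation by the highest power of $u$ which divides all its values, and then reduce modulo $u$. We obtain a nonzero derivation of $G$ of degree $\leq-r$. This contradicts Proposition~\ref{prop:der}.

\medskip
\noindent\textit{Step 4. The class $\kappa_Z$ extends across $U_0$.}

The divisor $\Delta=\cX+U_0$ has simple normal crossings. The projection $U\setminus U_0\to Z^\circ$ is a rational map from $U$ to the projective variety $\widetilde Z$ of Lemma~\ref{lem:hodge}. Resolve it by a proper morphism $\pi:W\to U$ which is an isomorphism over $U\setminus U_0$. We may assume that $W$ is smooth and that $\Delta_W=\pi^{-1}(\Delta)_{\rm red}$ has simple normal crossings.

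The resulting morphism $\rho:W\to\widetilde Z$ satisfies $\rho^{-1}(E_Z)\subset\Delta_W$. Hence we have maps
\begin{align*}
H^1\big(\widetilde Z,\Omega^n_{\widetilde Z}(\log E_Z)\big)
&\xrightarrow{\ \rho^*\ }H^1\big(W,\Omega^n_W(\log\Delta_W)\big)\\
&\ \cong\ H^1\big(U,\Omega^n_U(\log\Delta)\big)\longrightarrow H^1(U,\mathcal F).
\end{align*}
The isomorphism is Proposition~\ref{prop:log}, and the last map is reduction modulo $dt/t$. Applying these maps to the class of Lemma~\ref{lem:hodge}, we get $\kappa'\in H^1(U,\mathcal F)$ whose restriction to $Z^\circ\times\C^*$ is $\kappa_Z$.

\medskip
\noindent\textit{Step 5. Lifting the Euler field.}

We have $H^1(U\setminus U_0,\mathcal F)=H^1(U,\mathcal F)[t^{-1}]$. So \eqref{eq:generic} and Step 3 imply
\[
\kappa=t^a\kappa' .
\]
As $a>0$, the restriction of $\kappa$ to $U_0$ vanishes. This means that $e$ lifts to a section of $\cT_U|_{U_0}$. By Step 1, the lift is a $\C[u]$-linear derivation $\widetilde e$ of $\Gamma$ of degree zero. It agrees with $e$ modulo $u^r$, since this holds generically and $G[u]/(u^r)$ has no embedded primes.

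The space $\Gamma_m$ is filtered by powers of $u$, with quotients $u^jG_{m-j}$. On these quotients $\widetilde e$ acts by the distinct scalars $m-j$. So the eigenspace of $\widetilde e$ in $\Gamma_m$ with eigenvalue $m$ maps isomorphically onto $G_m\subset G[u]/(u^r)$. The sum of these eigenspaces over all $m$ is a subalgebra of $\Gamma$. We let $\psi$ be the inverse of its isomorphism with $G$.
\end{proof}

Fix a presentation
\[
G=\C[T_1,\dots,T_p]/(\Phi_1,\dots,\Phi_q)
\]
by bihomogeneous generators and relations. Let $\bar y_j\in G$ be the image of $T_j$. We give $T_j$ the degree and the weight of $\bar y_j$, and we denote the weight of $\Phi_l$ by $b_l$. Let $M$ be a positive integer bounding the degrees of the $\Phi_l$.

\begin{lemma}\label{lem:split}
If $F_B$ is an extension of slope $\lambda>0$, then $\gr B\to G$ has a section which is a homomorphism of bigraded algebras.
\end{lemma}

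\begin{proof}
Write $\Lambda=\gr B$. Let $J_m\subset\Lambda$ be the ideal generated by the monomials in $s_1,\dots,s_k$ of degree at least $m$, where $\deg s_i=d_i$. By \eqref{eq:index} and Lemma~\ref{lem:flat},
\[
\Lambda/J_r=G,\qquad J_m/J_{m+1}=G\otimes\C[s]_m .
\]
We show by induction on $m\geq r$ that the $\bar y_j$ have bihomogeneous lifts $z_j\in\Lambda$ with $\Phi_l(z)\in J_m$ for all $l$. For $m=r$ any lifts will do. For $m>M$ we get $\Phi_l(z)=0$, which is the lemma.

Suppose the $z_j$ are given for some $m$. Let $o_l\in G\otimes\C[s]_m$ be the class of $\Phi_l(z)$. Consider the linear map
\[
D:G^p\to G^q,\qquad D(g)_l=\sum_j\frac{\partial\Phi_l}{\partial T_j}(\bar y)\,g_j .
\]
It is enough to show that $o=(o_l)$ lies in $(\operatorname{im}D)\otimes\C[s]_m$. Indeed, we can then solve $D(g)=-o$ with $g_j$ of the same degree and weight as $z_j$. Adding a lift of $g_j$ to $z_j$ completes the induction step.

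Let $c$ be general, and take $\Gamma$ and $\psi$ from Lemma~\ref{lem:key}. The images of the $z_j$ define a degree preserving homomorphism $\phi:G\to\Gamma/(u^m)$, which agrees with $\psi$ modulo $u^r$. Suppose $\phi$ and $\psi$ agree modulo $u^i$, where $r\leq i<m$. Their difference modulo $u^{i+1}$ is $u^i$ times a derivation of $G$ of degree $-i$. This derivation vanishes by Proposition~\ref{prop:der}. Hence $\phi=\psi$ modulo $u^m$, and we can write
\[
\psi(\bar y_j)\equiv z_j+u^mg_j\pmod{u^{m+1}},\qquad g_j\in G .
\]
The equations $\Phi_l(\psi(\bar y))=0$ now give $o(c)+D(g)=0$, where $o(c)$ is the value of $o$ at $s=c$. So the image of $o$ in $(\operatorname{coker}D)\otimes\C[s]_m$ is a polynomial which vanishes on a Zariski dense set. It is therefore zero.
\end{proof}

\begin{theorem}\label{thm:extension}
Assume \eqref{eq:index} and \eqref{eq:sing}. Every special filtration $F$ of $R$ with integer weights and $A(F)=0$ has an extension of slope zero. In particular, after a base change, every special test configuration of $X$ is a complete intersection in a test configuration of $Y$ with normal central fibre, and their Futaki invariants are related by \eqref{eq:futaki}.
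\end{theorem}

\begin{proof}
By a \emph{lift} we mean a tuple $y=(y_j)$ of homogeneous elements of $B$, such that the image of $y_j$ lies in $F^{\wt T_j}R$ and has class $\bar y_j$. The elements $y_j$ and $f_i$ then generate $B$.

Introduce variables $S_i$ of degree $d_i$. For a monomial $S^\gamma$, write $|\gamma|=\sum\gamma_id_i$. We say that $\lambda\in\Q$ is \emph{allowed} for $y$ if, for every $l$, we can write
\begin{equation}\label{eq:relation}
\Phi_l(y)=\Psi_l(y,f)
\end{equation}
with $\Psi_l\in\C[T,S]$ homogeneous of the same degree as $\Phi_l$, in such a way that every monomial $T^\delta S^\gamma$ of $\Psi_l$ satisfies
\begin{equation}\label{eq:allowed}
\wt T^\delta>b_l\quad\text{if }\gamma=0,\qquad\qquad
\wt T^\delta+\lambda|\gamma|\geq b_l\quad\text{if }\gamma\neq0 .
\end{equation}

\medskip
\noindent\textit{Step 1. For any lift, all large $\lambda$ are allowed.}

The image of $\Phi_l(y)$ in $R$ has weight greater than $b_l$. Since the $\bar y_j$ generate $G$, this image is a combination of monomials in $y$ of weight greater than $b_l$. The remainder lies in $(f_1,\dots,f_k)$. This gives \eqref{eq:relation}, and \eqref{eq:allowed} holds for large $\lambda$.

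\medskip
\noindent\textit{Step 2. An allowed $\lambda$ gives an extension of slope $\lambda$.}

Give $S_i$ the weight $\lambda d_i$. Let $F_B$ be the image of the weight filtration under the surjection $\C[T,S]\to B$ defined by $(y,f)$. Then $B\to R$ preserves the filtrations, and $\gr B$ is a quotient of $\C[T,S]$. By \eqref{eq:relation} and \eqref{eq:allowed}, the part of $\Phi_l-\Psi_l$ of weight $b_l$ vanishes in $\gr B$. This part is congruent to $\Phi_l$ modulo $(S)$. So we have surjections
\[
G\to\gr B/(s_1,\dots,s_k)\to G
\]
whose composition is the identity. Both are isomorphisms.

\medskip
\noindent\textit{Step 3. If $\lambda\in\frac1{M!}\Z$ is positive and allowed for some lift, then $\lambda-\frac1{M!}$ is allowed for some lift.}

Let $F_B$ be the extension from Step 2, and let $\phi:G\to\gr B$ be the section from Lemma~\ref{lem:split}. Choose homogeneous $y'_j\in F^{\wt T_j}B$ with class $\phi(\bar y_j)$. Then $y'$ is a lift, and $\Phi_l(y')$ has weight strictly greater than $b_l$ in $B$.

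The classes $\phi(\bar y_j)$ and $s_i$ generate $\gr B$. Hence $\Phi_l(y')=\Psi'_l(y',f)$, where every monomial $T^\delta S^\gamma$ of $\Psi'_l$ satisfies the strict inequality $\wt T^\delta+\lambda|\gamma|>b_l$. If $\gamma\neq0$, then $1\leq|\gamma|\leq M$, so that
\[
\lambda>\frac{b_l-\wt T^\delta}{|\gamma|}\in\frac1{M!}\Z .
\]
Therefore $\lambda-\frac1{M!}$ is allowed for $y'$.

\medskip
Starting from a large integer and repeating Step 3, we find a lift for which $0$ is allowed. Step 2 and Lemma~\ref{lem:flat} complete the proof.
\end{proof}

\section{Application of the Extension Theorem}

Theorem~\ref{thm:extension} holds for every Fano manifold $Y$. When $Y$ is K-semistable, it has the following consequence.

\begin{theorem}\label{thm:descent}
Let $Y$ be a Fano manifold with $-K_Y=\ell H$. Let $X\subset Y$ be a complete intersection of dimension $n\geq2$ of members of $|d_1H|,\dots,|d_kH|$, and suppose that $r=\ell-\sum d_i$ satisfies $1\leq r\leq\min d_i$. Assume that $X$ is smooth or $1$-Du Bois, or that $k=1$ and $\ta(X)\geq\ell/d_1$.
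\begin{enumerate}
\item If $Y$ is K-semistable, then $X$ is K-semistable.
\item If $Y$ is K-stable, then $X$ is K-stable.
\item If $Y$ is K-polystable, then every special test configuration of $X$ with zero Futaki invariant is induced, after a base change, by a one parameter subgroup of $\operatorname{Aut}(Y)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $F$ be a nontrivial special filtration of $R$, reindexed to have integer weights and $A(F)=0$. Let $F_B$ be its extension of slope zero. Then $F_B$ is normal, and it is nontrivial because $G$ is a quotient of $\gr B$. By \eqref{eq:futaki}, $\beta(F)$ and $\beta(F_B)$ have the same sign. The first two parts follow from Proposition~\ref{prop:K}. If $Y$ is K-polystable and $\beta(F)=0$, then $F_B$ defines a product test configuration. This is the third part.
\end{proof}

For projective space the third part is explicit.

\begin{lemma}\label{lem:linear}
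In Theorem~\ref{thm:descent}, let $(Y,H)=(\CP^N,\cO(1))$. Suppose $X$ has a nontrivial special test configuration with zero Futaki invariant and central fibre $X_0$. Then there is a nontrivial one parameter subgroup $\chi:\C^*\to SL(N+1)$ such that all the limits $s_i=\lim_{\tau\to0}\chi(\tau)\cdot f_i$ exist, and $X_0=\{s_1=\dots=s_k=0\}$.
\end{lemma}

\begin{proof}
The extension $F_B$ of slope zero defines a product test configuration. So it is given by weights $w_0,\dots,w_N$ on suitable linear coordinates $x_0,\dots,x_N$, and these weights are not all equal. Since $\Omega_B=dx_0\wedge\dots\wedge dx_N$, we have $\sum w_j=A(F_B)=0$. Each $f_i$ lies in $F^0B$, and $s_i$ is its component of weight zero. Take $\chi(\tau)\cdot x_j=\tau^{w_j}x_j$.
\end{proof}

\begin{theorem}\label{thm:ci}
Let $X\subset\CP^{n+k}$ be a smooth complete intersection of dimension $n\geq2$ and degrees $2\leq d_1\leq\dots\leq d_k$. Suppose that
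\[
1\leq n+k+1-\sum_i d_i\leq d_1 ,
\]
and that $X$ is not a quadric surface. Then $X$ is K-stable and admits a KE metric. The K\"ahler Ricci flow from any metric in $2\pi c_1(X)$ converges exponentially fast to this metric.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:descent}, $X$ is K-semistable. If it is not K-stable, we can take $\chi$ and $X_0$ as in Lemma~\ref{lem:linear}.

The discriminant of complete intersections (\cite{Be12}) is an $SL(n+k+1)$-invariant polynomial in $(f_1,\dots,f_k)$. It is nonzero exactly when these forms define a smooth subscheme of codimension $k$. By invariance and continuity, it has the same value at $(s_1,\dots,s_k)$. So $X_0$ is a smooth complete intersection of the same degrees, and it is preserved by $\chi$.

Under our assumptions $X_0$ is not a quadric hypersurface. Hence only finitely many projective transformations preserve it (\cite{Be13}). This is a contradiction, so $X$ is K-stable.

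By \cite{CDS} and \cite{Tian15}, $X$ has a KE metric, and by K-stability it has no nonzero holomorphic vector field. The $F$-functional is then proper \cite{Tian97}. The statement about the flow follows from \cite{TZ} or from \cite[Theorem 4.2]{CW}.
\end{proof}

The quadric surface is KE as well, since it is $\CP^1\times\CP^1$. As every degree is at least two, the inequality in Theorem~\ref{thm:ci} is automatic when the index is at most two.

\begin{corollary}
Every smooth Fano complete intersection of index at most two in projective space admits a KE metric. It is K-stable unless it is $\CP^1$ or a quadric surface.
\end{corollary}

\begin{remark}
Other ambient manifolds give further examples. A rational homogeneous space is KE, so its $1$-Du Bois complete intersections satisfying \eqref{eq:index} are K-semistable. A smooth Fano intersection $Y$ of two quadrics is K-stable (\cite{AGP}). So every $1$-Du Bois complete intersection in $Y$ satisfying \eqref{eq:index} is K-stable. Here the index can be arbitrarily large although two of the equations are quadratic.
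\end{remark}

We now turn to singular hypersurfaces.

\begin{theorem}\label{thm:singular}
Let $X\subset\CP^{n+1}$ be a hypersurface of degree $d\geq3$ with $\frac{n+2}2\leq d\leq n+1$.
\begin{enumerate}
\item If $\ta(X)\geq\frac{n+2}d$, then $X$ is K-semistable. If $X$ is also GIT polystable, then it is K-polystable.
\item If $\ta(X)>\frac{n+2}d$, then $X$ is K-stable. In particular, it admits a singular KE metric.
\end{enumerate}
\end{theorem}

\begin{proof}
The index $r=n+2-d$ satisfies $1\leq r\leq d$, and $1+\frac rd=\frac{n+2}d$. So $X$ is K-semistable by Theorem~\ref{thm:descent}. By \cite{LWX}, it has a special test configuration with zero Futaki invariant and K-polystable central fibre $X_0$. By Lemma~\ref{lem:linear}, an equation of $X_0$ lies in the closure of the $SL(n+2)$-orbit of the equation of $X$. If this orbit is closed, then $X\cong X_0$. This proves the first part.

If $\ta(X)>\frac{n+2}d$, then $X$ is GIT stable by Park's theorem \cite[Theorem A]{Park}. So the subgroup $\chi$ of Lemma~\ref{lem:linear} cannot exist, and $X$ is K-stable. The KE metric exists by \cite{LTW} and \cite{LXZ}.
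\end{proof}

\begin{corollary}
Let $X\subset\CP^{n+1}$ have degree $d\geq3$ with $\frac{n+2}2\leq d\leq n+1$. Suppose that the projectivized tangent cone at each singular point is smooth, and that $X$ is not a cone. Then $X$ is K-stable.
\end{corollary}

\begin{proof}
Every multiplicity is at most $d-1$, so $\ta(X)\geq\frac{n+1}{d-1}$. This is greater than $\frac{n+2}d$ because $d<n+2$.
\end{proof}

\begin{remark}
The strict inequality in the second part of Theorem~\ref{thm:singular} is needed. The cubic surface $x_0^3=x_1x_2x_3$ has minimal exponent $\frac43$, and it is not K-stable because a torus acts on it. Some bound on the index is also needed in Theorem~\ref{thm:descent}. A smooth hyperplane section of the Grassmannian $\operatorname{Gr}(2,5)$ has $r=4$ and $d_1=1$, and it is not K-semistable (\cite{Fu17}). In our proof the bound enters through \eqref{eq:trivial}, which is what places the obstruction class in the cohomology of logarithmic forms.
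\end{remark}

\end{document}
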